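\documentclass[12pt,a4paper]{amsart}
\usepackage[top=35mm,bottom=40mm,left=30mm,right=30mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\m}{\mathbf m}
\newcommand{\ep}{\epsilon}
\newcommand{\lio}{\boldsymbol\lambda}
\newcommand{\mob}{\boldsymbol\mu}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Distality, skew products and M\"obius disjointness}
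\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sensitivity along finite and infinite IP-sets singles out two classes of minimal systems: the $\infty$-step nilsystems and the distal systems. The M\"obius function is orthogonal to the first class, and the second has been studied as a special case of Sarnak's conjecture.

We prove the following.
(1) The logarithmic Sarnak and Chowla conjectures are equivalent to the case of minimal distal systems, and even to the case of minimal skew products on finite-dimensional tori.
(2) The case of skew products on $\T^3$ already implies the local Fourier uniformity conjecture.
(3) A bounded sequence is a limit in mean of distal sequences if and only if its Furstenberg system is distal. It is orthogonal to all distal sequences if and only if it is orthogonal to the distal factor of that system. No ergodicity is assumed.
\end{abstract}

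\maketitle

\section{Introduction}

A \emph{topological dynamical system} (t.d.s.) is here a compact metric space $X$ together with a homeomorphism $T$. We write $\T=\R/\Z$ and $e(t)=e^{2\pi it}$. We explain where the problem comes from and then list the results.

Auslander and Yorke \cite{AY} showed that a minimal system which is not sensitive is equicontinuous. Huang, Kolyada and Zhang \cite{HKZ} and Ye and Yu \cite{YY} refined this by asking how large the set of separation times can be. Call a system \emph{strongly $\F$-sensitive} if, for some $\delta>0$, every non-empty open set contains two points whose orbits are more than $\delta$ apart along a set in the family $\F$. Let $\F_{ip}$ be the family of IP-sets, and $\F_{fip}$ the family of sets containing finite IP-sets of every length. By \cite{YY}, a minimal system fails to be strongly $\F_{fip}$-sensitive exactly when it is an almost one-to-one extension of its maximal $\infty$-step nilfactor. It fails to be strongly $\F_{ip}$-sensitive exactly when it is an almost one-to-one extension of its maximal distal factor.

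So the step from nilsystems to distal systems is the step from finite IP-sets to infinite ones. We ask how large this step is, and we measure it by the sequences that an orbit can imitate.

The best known test sequences are the M\"obius function $\mob$ and the Liouville function $\lio$. Put
$$\E_{n\le N}\,a(n)=\frac1N\sum_{n=1}^Na(n),\qquad
\E^{\log}_{n\le N}\,a(n)=\Big(\sum_{n=1}^N\frac1n\Big)^{-1}\sum_{n=1}^N\frac{a(n)}n .$$
A bounded sequence $u$ is \emph{orthogonal} to $(X,T)$ if $\E_{n\le N}u(n)f(T^nx)\to0$ for all $f\in C(X)$ and $x\in X$. \emph{Logarithmic orthogonality} is the weaker property defined with $\E^{\log}$. Sarnak conjectured that $\mob$ is orthogonal to every system of zero entropy. The \emph{logarithmic Sarnak conjecture} says that $\lio$ is logarithmically orthogonal to every such system. The \emph{logarithmic Chowla conjecture} says that $\E^{\log}_{n\le N}\lio(n+h_1)\cdots\lio(n+h_k)\to0$ for all $k\ge1$ and distinct $h_1,\dots,h_k\ge0$. Tao \cite{Tao} proved that the last two conjectures are equivalent.

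Green and Tao \cite{GT} proved Sarnak's conjecture for nilsystems, and hence for $\infty$-step nilsystems. Liu and Sarnak \cite{LS} began the study of the remaining distal systems. The basic examples are Furstenberg's \cite{F61} \emph{skew products over $\alpha$}, that is, the maps
$$T(t_1,\dots,t_d)=\big(t_1+\alpha,\ t_2+\phi_1(t_1),\ \dots,\ t_d+\phi_{d-1}(t_1,\dots,t_{d-1})\big)$$
of $\T^d$, where the $\phi_j:\T^j\to\T$ are continuous. For $d=2$ the conjecture is known when $\phi_1$ is analytic \cite{LS,Wang}, smooth \cite{HWY}, of class $C^{2+\ep}$ \cite{KLR} or of class $C^{1+\ep}$ \cite{dF}. Logarithmic orthogonality is known for zero entropy systems with countably many ergodic measures \cite{FH}, and for continuous skew products on $\T^2$ \cite{HTX}. We show that this line of work, continued to all dimensions, contains the whole logarithmic conjecture.

Our results are as follows.

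\begin{thmx}\label{A}
Fix an irrational $\alpha$. The following statements are equivalent:
\begin{enumerate}
\item the logarithmic Chowla conjecture holds;
\item the logarithmic Sarnak conjecture holds;
\item $\lio$ is logarithmically orthogonal to every minimal distal system;
\item for every $d$, $\lio$ is logarithmically orthogonal to every minimal skew product over $\alpha$ on $\T^d$.
\end{enumerate}
All four hold if $\mob$ is orthogonal to all minimal skew products on tori.
\end{thmx}

\begin{thmx}\label{B}
Let $\alpha$ be irrational and $s\ge0$. If a bounded sequence $u$ is orthogonal to every minimal skew product over $\alpha$ on $\T^{s+2}$, then
$$\lim_{H\to\infty}\limsup_{N\to\infty}\ \E_{n\le N}\sup_{P\in\R[x],\ \deg P\le s}\big|\E_{h\le H}\,u(n+h)e(P(h))\big|=0 .$$
The same holds with logarithmic orthogonality and $\E^{\log}_{n\le N}$.
\end{thmx}

For $u=\mob$ and $s=0$ the conclusion is a theorem of Matom\"aki and Radziwi\l\l\ \cite{MR}. For $s=1$ it is the local Fourier uniformity conjecture. As far as we know, this has been proved only when $H$ grows fast enough with $N$; see \cite{MRTTZ}. So Theorem \ref{B} identifies an obstacle to passing from $\T^2$ to $\T^3$.

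Both theorems come from a flexibility of distal orbits, which can be described exactly. A \emph{distal sequence} is a sequence $f(T^nx)$ with $(X,T)$ minimal and distal, $x\in X$ and $f\in C(X)$. Averaging sequences $\m=(m_k)$, the mean square seminorm $\|\cdot\|_\m$, Furstenberg systems and the measurable distal factor $\D$ are defined in Section \ref{s2}.

\begin{thmx}\label{C}
Let a bounded sequence $u$ have the Furstenberg system $(\Omega,\mu,S)$ along $\m$, and let $U(\omega)=\omega(0)$. Then
$$\inf\{\|u-a\|_\m:\ a\text{ is a distal sequence}\}=\|U-E(U|\D(\Omega))\|_{L^2(\mu)} .$$
In particular, this infimum is $0$ if and only if $(\Omega,\mu,S)$ is distal. Moreover, $m_k(u\bar a)\to0$ for every distal sequence $a$ if and only if $E(U|\D(\Omega))=0$.
\end{thmx}

\begin{thmx}\label{D}
Let $(\Omega,S)$ be a t.d.s.\ and let $\omega_0$ be generic along $\m$ for a measure $\mu$, not necessarily ergodic. Give $\Omega\times\T$ the measure $\mu\times\mathrm{Leb}$ and the map $(\omega,t)\mapsto(S\omega,t+\alpha)$. For all but countably many $\alpha$ there are a minimal distal system $(X,T)$, a point $x_0\in X$ and a Borel map $p:\Omega\times\T\to X$ such that:
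\begin{enumerate}
\item $p$ generates the distal factor $\D(\Omega\times\T)$;
\item $(S^n\omega_0,n\alpha,T^nx_0)$ is generic along $\m$ for the measure carried by the graph of $p$.
\end{enumerate}
\end{thmx}

The analogue of Theorem \ref{C} for $\infty$-step nilsystems is false (Example \ref{ex}). Table \ref{t1} compares the three classes.

\begin{table}[h]
\caption{Three classes of minimal systems}\label{t1}
\begin{tabular}{|l|l|l|}
\hline
class & orbit of every point & orthogonality to $\lio$\\ \hline
equicontinuous & $\Delta^*$-recurrent & known (Davenport)\\ \hline
$\infty$-step nilsystems & $\F_{fip}^*$-recurrent & known (Green--Tao)\\ \hline
distal & $\F_{ip}^*$-recurrent & implies logarithmic Chowla\\ \hline
\end{tabular}
\end{table}

We stress that none of the conjectures in Theorem \ref{A} is proved here. We also do not reduce the non-logarithmic Sarnak conjecture to the distal case. The skew products that we build are only continuous.

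The closest earlier work is the following. Lindenstrauss \cite{Lin} proved that an ergodic measurably distal system has a minimal distal model, and Lemma \ref{lin} is a version of his cocycle theorem. Theorem \ref{D} removes ergodicity and also controls a prescribed generic orbit; both are needed for the applications. Concatenating longer and longer orbit segments to obtain information on short intervals is a device of \cite{AKLR18}. It is used in \cite{KKLR} to characterize orthogonality to classes defined by their invariant measures, and Theorem \ref{C} is modelled on that characterization. The systems produced by concatenation are in general neither minimal nor distal. Minimality can be recovered with Toeplitz sequences \cite{AKLR17}, but an infinite subshift is never distal. The new point is that the jumps between segments can be absorbed into a uniformly small change of a cocycle. We do this by conjugations supported on thin towers, in the manner of Anosov and Katok.

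Section \ref{s2} collects definitions and known facts. Section \ref{s3} contains the main construction. Theorems \ref{A} and \ref{B} are proved in Section \ref{s4}, and Theorems \ref{C} and \ref{D} in Section \ref{s5}.

\section{Preliminaries}\label{s2}

\subsection{Distal systems}
A t.d.s.\ is \emph{distal} if $\inf_n d(T^nx,T^ny)>0$ whenever $x\ne y$. Distal systems have zero entropy \cite{Parry}. All their orbit closures are minimal \cite{F81}, so a distal system with a dense orbit is minimal.

Let $\Sp_r$ be the unit sphere of $\C^r$. Let $\mathfrak b_r$ be the set of skew-Hermitian $r\times r$ matrices of operator norm at most $\pi$. The principal logarithm is a Borel map $U(r)\to\mathfrak b_r$, and $\|\exp A-\exp B\|\le\|A-B\|$ on $\mathfrak b_r$. If $(X,T)$ is distal and $\psi:X\to U(r)$ is continuous, then
$$T_\psi(x,z)=(Tx,\psi(x)z)$$
is a distal homeomorphism of $X\times\Sp_r$. For maps $\sigma,h:X\to U(r)$ we put $\sigma^{(0)}=I$ and
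$$\sigma^{(n)}(x)=\sigma(T^{n-1}x)\cdots\sigma(x),\qquad \sigma^h(x)=h(Tx)\sigma(x)h(x)^{-1}.$$
We identify $\T$ with $U(1)=\Sp_1$.

\subsection{Averages and generic points}
An \emph{averaging sequence} is a sequence $\m=(m_k)$ of finitely supported probability measures on $\Z_+$ with
$$v_k:=\sum_{n\in\Z}|m_k(n+1)-m_k(n)|\longrightarrow0 .$$
Ordinary and logarithmic averages along any $N_k\to\infty$ are examples. We write $m_k(a)=\sum_nm_k(n)a(n)$ and $\|a\|_\m=\limsup_km_k(|a|^2)^{1/2}$. If $|a|\le1$, shifting $a$ by $j$ changes $m_k(a)$ by at most $|j|v_k$. Hence the mass of a finite set tends to $0$, and the mass of a periodic set tends to its density.

A sequence $(y_n)$ in a compact metric space is \emph{generic} for $\kappa$ along $\m$ if $\sum_nm_k(n)\delta_{y_n}\to\kappa$ weakly. A point of a t.d.s.\ is generic if its orbit is, and then $\kappa$ is invariant. Every sequence is generic along some subsequence of $\m$.

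Extend a bounded sequence $u$ by $0$ to all of $\Z$. Regard it as a point of $\Omega=K^\Z$, where $K$ is a closed disc, and let $S$ be the shift. If $u$ is generic for $\mu$ along $\m$, then $(\Omega,\mu,S)$ is its \emph{Furstenberg system} along $\m$.

\subsection{The measurable distal factor}
Let $(Y,\kappa,S)$ be an invertible measure preserving system on a standard probability space. Factors are invariant $\sigma$-algebras, taken modulo null sets. A \emph{generalized eigenfunction} over a factor $\A$ is a measurable map $F:Y\to\Sp_r$ such that $F\circ S=\sigma F$ for some $\A$-measurable $\sigma:Y\to U(r)$.

Call $\A$ \emph{saturated} if every generalized eigenfunction over $\A$ is $\A$-measurable. Intersections of saturated factors are saturated. The smallest saturated factor $\D(Y)$ is the maximal distal factor of Furstenberg and Zimmer. The system is \emph{distal} if $\D(Y)$ is the whole $\sigma$-algebra.

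An invariant measure of a minimal distal t.d.s.\ defines a distal system \cite{F63,Parry}. Distal systems form a class closed under factors and countable joinings. A joining with a member of such a class is relatively independent over the largest factor in the class; see \cite[Section 2]{KKLR}. This gives the next lemma, which is used only for Theorem \ref{C}.

\begin{lem}\label{char}
Let $\rho$ be a joining of $(\Omega,\mu,S)$ with an invariant measure of a minimal distal system $X$. Then $E_\rho(g|\Omega)$ is $\D(\Omega)$-measurable for every $g\in C(X)$.
\end{lem}

\subsection{Nilsequences in short intervals}
A \emph{nilmanifold} is a quotient $G/\Gamma$, where $G$ is a connected, simply connected nilpotent Lie group and $\Gamma$ is a discrete cocompact subgroup. The following is due to Tao \cite[Theorem 1.8 and the remarks on it]{Tao}. For the formulation with iterated limits see also \cite{Fr,HXY}.

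\begin{thm}\label{tao}
The logarithmic Chowla and Sarnak conjectures are equivalent. They hold provided that, for every nilmanifold $G/\Gamma$ and every Lipschitz function $F$ on it,
\begin{equation}\label{nil}
\lim_{H\to\infty}\limsup_{N\to\infty}\ \E^{\log}_{n\le N}\sup_{g\in G,\ y\in G/\Gamma}\big|\E_{h\le H}\,\lio(n+h)F(g^hy)\big|=0 .
\end{equation}
\end{thm}

\subsection{A technical lemma}
We shall need bounds that hold for all $k$ at once.

\begin{lem}\label{unif}
Let $\m$ be an averaging sequence and $\ep>0$.
\begin{enumerate}
\item If $a\ge0$ and $\limsup_km_k(a)<\ep$, then $\sup_km_k(a1_{[M,\infty)})\le\ep$ for all large $M$.
\item For each $\ell\ge0$ there is $R$ with the following property. If $Q\subset[R,\infty)$ and distinct elements of $Q$ differ by at least $R$, then $\sup_km_k(Q+[0,\ell])\le\ep$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Only finitely many $k$ have $m_k(a)>\ep$. Take $M$ beyond their supports.

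(2) Choose $R_0>\ell$ with $2(\ell+1)/R_0<\ep/2$. If $R\ge R_0$, then any $R_0$ consecutive integers contain at most $2(\ell+1)$ points of $Q+[0,\ell]$. Averaging over $R_0$ shifts gives $m_k(Q+[0,\ell])\le\ep/2+R_0v_k$. This is at most $\ep$ for all but finitely many $k$. Take $R\ge R_0$ beyond the supports of the exceptional $m_k$.
\end{proof}

\section{Extending a distal model}\label{s3}

In this section we fix an averaging sequence $\m$, a t.d.s.\ $(Y,S)$ and a point $y_0$ which is generic for a measure $\kappa$. Put $y_n=S^ny_0$.

\begin{defn}
A \emph{model} is a quadruple $(X,T,x_0,p)$ with the following properties. The system $(X,T)$ is infinite, minimal and distal, $x_0\in X$, and $p:Y\to X$ is Borel. The sequence $(y_n,T^nx_0)$ is generic for the image of $\kappa$ under $y\mapsto(y,p(y))$.
\end{defn}

This image measure is invariant, so $p\circ S=T\circ p$ almost everywhere. Hence $p$ generates a factor $\A_p$ of $(Y,\kappa,S)$, and $\nu=p_*\kappa$ is $T$-invariant. All our results rest on the following theorem.

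\begin{thm}\label{step}
Let $(X,T,x_0,p)$ be a model and let $F:Y\to\Sp_r$ be a generalized eigenfunction over $\A_p$. Then there are a continuous map $\psi:X\to U(r)$, a Borel map $H:X\to U(r)$ and a point $z_0\in\Sp_r$ such that
$$\big(X\times\Sp_r,\ T_\psi,\ (x_0,z_0),\ p'\big),\qquad p'(y)=\big(p(y),\,H(p(y))F(y)\big),$$
is a model. In particular, $\A_{p'}$ is generated by $\A_p$ and $F$.
\end{thm}

We first make the cocycle of $F$ continuous. We then correct it so that one particular orbit follows $F$.

\subsection{Making the cocycle continuous}
We include a proof of the next lemma because $\nu$ need not be ergodic.

\begin{lem}[cf.\ \cite{Lin}]\label{lin}
Let $(X,T)$ be an infinite minimal system, $\nu$ an invariant probability measure and $\sigma:X\to U(r)$ a Borel map. There is a Borel map $G:X\to U(r)$ such that $\sigma^G$ agrees $\nu$-a.e.\ with a continuous map $X\to U(r)$.
\end{lem}

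\begin{proof}
We claim the following. Given a Borel $\sigma$, a continuous $\phi$, an integer $L\ge2$ and $\delta>0$, there are a Borel $h$ and a continuous $\phi'$, all with values in $U(r)$, such that
$$\nu(h\ne I)\le4L\,\nu(\sigma\ne\phi),\qquad\|\phi'-\phi\|_\infty\le\pi/L,\qquad\nu(\sigma^h\ne\phi')<\delta .$$

Cover $X$ by finitely many open sets $O$ with $O\cap T^jO=\emptyset$ for $0<j<L$. Going through these sets one by one, we obtain a Borel set $B$ which is maximal subject to $B\cap T^jB=\emptyset$ for $0<j<L$. Every orbit visits $B$, with gaps in $[L,2L)$.

Let $b\in B$ have return time $\ell$. Let $\ell A$ be the principal logarithm of $\phi^{(\ell)}(b)^{-1}\sigma^{(\ell)}(b)$, so that $\|A\|\le\pi/L$. Define
$$h(T^jb)=\phi^{(j)}(b)\exp(jA)\,\sigma^{(j)}(b)^{-1}\qquad(0\le j\le\ell).$$
This equals $I$ for $j=0$ and for $j=\ell$, so $h$ is well defined. If $\sigma=\phi$ at $b,\dots,T^{\ell-1}b$, then $h=I$ at these points. This gives the first inequality. For $0\le j<\ell$ we have
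$$\sigma^h(T^jb)=\phi^{(j+1)}(b)\exp(A)\,\phi^{(j)}(b)^{-1}=\phi(T^jb)\exp\big(\phi^{(j)}(b)A\,\phi^{(j)}(b)^{-1}\big).$$
Thus $\sigma^h=\phi\exp(A')$ for a Borel map $A':X\to L^{-1}\mathfrak b_r$. By the theorems of Lusin and Tietze, $A'$ agrees outside a set of measure less than $\delta$ with a continuous map $A''$ into the same ball. The map $\phi'=\phi\exp(A'')$ proves the claim.

Start with $\sigma_0=\sigma$ and $\phi_0=I$. Apply the claim to $(\sigma_{i-1},\phi_{i-1})$ with $L=2^i$ and $\delta=8^{-i}$ to obtain $h_i$ and $\phi_i$, and put $\sigma_i=\sigma_{i-1}^{h_i}$. The $\phi_i$ converge uniformly to some $\phi$. By the Borel--Cantelli lemma, almost everywhere $h_i=I$ and $\sigma_i=\phi_i$ for all large $i$. So $G=\lim_i h_i\cdots h_1$ exists and $\sigma^G=\phi$ almost everywhere.
\end{proof}

\subsection{Following a prescribed orbit}
A continuous cocycle is not yet enough. Along the orbit of $y_0$ the equation for $F$ holds only on average. So a true orbit of the skew product stays close to $F$ only for a bounded time, and we must keep steering it.

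\begin{proof}[Proof of Theorem \ref{step}]
Replace $Y$ by $Y\times X$, the point $y_0$ by $(y_0,x_0)$, and $\kappa$ by the graph measure. Then we may assume that $p$ is a topological factor map and that $x_n:=T^nx_0=p(y_n)$ for all $n\in\Z$. By Lemma \ref{lin}, after replacing $F$ by $(G\circ p)F$, we may also assume that
$$F(Sy)=\phi(p(y))F(y)\qquad\text{for $\kappa$-a.e.\ }y,$$
where $\phi:X\to U(r)$ is continuous. Put $\Phi_n=\phi^{(n)}(x_0)$ and fix any $z_0\in\Sp_r$. Choose non-empty open sets $O_i\subset X$ and points $\zeta_i\in\Sp_r$, for $i\ge1$, such that every non-empty open subset of $X\times\Sp_r$ contains some $O_i\times\{\zeta_i\}$.

\smallskip
\emph{Step 1: the scales.} Choose $L_i\ge2^{2i+1}$ so large that every orbit segment of length $L_i-2^{i+1}$ meets $O_i$. Define
$$\tau_i(n)=\min\{1,\ 2^{-i}\operatorname{dist}(n,L_i\Z)\}.$$
The periodic set $\{\tau_i<1\}$ has density less than $2^{-i}$.

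Write $F=\exp(A)z_0$ with a Borel map $A:Y\to\mathfrak b_r$. Approximating $A$ by continuous maps, we find continuous $F_i:Y\to\Sp_r$ with $\int\|F_i-F\|\,d\kappa<2^{-i}/L_i$. Set $F_0=F_1$ and
\begin{align*}
\eta_i(n)&=\|F_i(y_{n+1})-\phi(x_n)F_i(y_n)\|,\\
E_i(n)&=2\cdot1_{\{\tau_i<1\}}(n)+\sum_{j=1}^{L_i}\eta_i(n-j)+\|F_i(y_n)-F_{i-1}(y_n)\| .
\end{align*}
Since $y_0$ is generic, $\lim_km_k(\eta_i)\le2\int\|F_i-F\|\,d\kappa$. Therefore
$$\lim_km_k(E_i)<(2+2+1)2^{-i}.$$
By Lemma \ref{unif} there are integers $0<M_1<M_2<\cdots$, with $M_i$ and $M_{i+1}$ divisible by $L_i$, such that for every $k$
\begin{equation}\label{e1}
m_k(E_i1_{[M_i,\infty)})\le5\cdot2^{-i},\qquad m_k([M_i,M_i+L_i))\le2^{-i}.
\end{equation}
The interval $J_i=[M_i,M_{i+1})$ is a union of \emph{blocks} $[a,a+L_i)$ with $a\in L_i\Z$.

\smallskip
\emph{Step 2: the conjugating maps.} We construct continuous maps $h_i:X\to U(r)$ by induction on $i$. Write $H_i=h_1\cdots h_i$ and $H_0=I$.

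For each block $[a,a+L_i)\subset J_i$ other than the first, choose $A_a\in\mathfrak b_r$ with
\begin{equation}\label{e2}
\exp(A_a)z_0=\Phi_a^{-1}F_i(y_a).
\end{equation}
The first block contains a time $n_i$ with $\tau_i(n_i)=1$ and $x_{n_i}\in O_i$. For this block choose $A_{M_i}\in\mathfrak b_r$ with
\begin{equation}\label{e3}
H_{i-1}(x_{n_i})\,\Phi_{n_i}\exp(A_{M_i})z_0=\zeta_i .
\end{equation}
Put $\xi_i(n)=\tau_i(n)A_a$ on the block $[a,a+L_i)$, and $\xi_i(n)=0$ outside $J_i$. As $\tau_i$ vanishes on $L_i\Z$, we have $\|\xi_i(n+1)-\xi_i(n)\|\le\pi2^{-i}$ for all $n$.

Let $R_i\ge2^i(M_{i+1}+1)$ be at least the number given by Lemma \ref{unif}(2) for $\ell=M_{i+1}$ and $\ep=2^{-i}$. The point $x_0$ is not periodic. So it has an open neighbourhood $B_i$ such that $B_i,TB_i,\dots,T^{R_i}B_i$ are pairwise disjoint. Take a continuous function $\chi_i:X\to[0,1]$ with $\chi_i(x_0)=1$ and with compact support inside $B_i$. Define
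$$h_i(T^nb)=\phi^{(n)}(b)\exp\big(\chi_i(b)\xi_i(n)\big)\phi^{(n)}(b)^{-1}\qquad(b\in B_i,\ 0\le n\le M_{i+1}),$$
and $h_i=I$ elsewhere. Then $h_i$ is continuous, and
\begin{equation}\label{e4}
\nu(h_i\ne I)\le2^{-i},\qquad\|\phi^{h_i}-\phi\|_\infty\le\pi2^{-i}.
\end{equation}
The first bound follows from the choice of $R_i$. For the second, let $x=T^nb$ with $b\in B_i$ and $0\le n<M_{i+1}$. Then
$$\phi^{h_i}(x)=\phi^{(n+1)}(b)\exp\big(\chi_i(b)\xi_i(n+1)\big)\exp\big(-\chi_i(b)\xi_i(n)\big)\phi^{(n)}(b)^{-1},$$
while $\phi(x)=\phi^{(n+1)}(b)\phi^{(n)}(b)^{-1}$. At every other point $h_i(x)=h_i(Tx)=I$, because $\xi_i(0)=\xi_i(M_{i+1})=0$.

Let $V_i=\{t\ge1:x_t\in B_i\}+[0,M_{i+1}]$. Distinct visits of the orbit of $x_0$ to $B_i$ are more than $R_i$ apart, and $0$ is one of them. Hence
\begin{equation}\label{e5}
\sup_km_k(V_i)\le2^{-i},\qquad h_i(x_n)=I\ \text{ for all } n\in\Z_+\setminus(J_i\cup V_i).
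\end{equation}

\smallskip
\emph{Step 3: the limit system.} We have $\phi^{H_i}=(\phi^{h_i})^{H_{i-1}}$, so $\|\phi^{H_i}-\phi^{H_{i-1}}\|_\infty\le\pi2^{-i}$ by \eqref{e4}. Thus $\phi^{H_i}$ converges uniformly to a continuous map $\psi$. Again by \eqref{e4}, $H_i$ converges $\nu$-a.e.\ to a Borel map $H$.

Write $T_\psi^n(x_0,z_0)=(x_n,z_n)$. For $0\le n\le M_{j+1}$ we have $h_j(x_n)=\Phi_n\exp(\xi_j(n))\Phi_n^{-1}$. In particular $h_j(x_n)=I$ for $0\le n\le M_j$. So for $n\in J_i$,
\begin{equation}\label{e6}
z_n=\lim_jH_j(x_n)\Phi_nH_j(x_0)^{-1}z_0=H_{i-1}(x_n)\,\Phi_n\exp(\xi_i(n))z_0 .
\end{equation}
By \eqref{e3}, $z_{n_i}=\zeta_i$. The orbit of $(x_0,z_0)$ is therefore dense, and the distal system $(X\times\Sp_r,T_\psi)$ is minimal.

\smallskip
\emph{Step 4: genericity.} Let $n$ lie in a block $[a,a+L_i)\subset J_i$ other than the first, and suppose that $\tau_i(n)=1$. By \eqref{e2},
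$$\|\Phi_n\exp(\xi_i(n))z_0-F_i(y_n)\|=\|\Phi_a^{-1}F_i(y_a)-\Phi_n^{-1}F_i(y_n)\|\le\sum_{t=a}^{n-1}\eta_i(t).$$
For all other $n\in J_i$ the left side is at most $2$. Put
$$D_j=E_j1_{[M_j,\infty)}+2\cdot1_{[M_j,M_j+L_j)}+2\cdot1_{V_j}.$$
By \eqref{e1} and \eqref{e5}, $m_k(D_j)\le9\cdot2^{-j}$ for all $j$ and $k$.

Fix $q\ge1$, and let $n\in J_i$ with $i>q$. By \eqref{e5}, $H_{i-1}(x_n)=H_q(x_n)$ unless $n\in V_j$ for some $j$ with $q<j<i$. So \eqref{e6} gives
\begin{align*}
\|z_n-H_q(x_n)F_q(y_n)\|
&\le\|H_{i-1}(x_n)-H_q(x_n)\|+\|\Phi_n\exp(\xi_i(n))z_0-F_i(y_n)\|\\
&\qquad+\sum_{j=q+1}^i\|F_j(y_n)-F_{j-1}(y_n)\|\ \le\ \sum_{j>q}D_j(n).
\end{align*}
This holds for all but finitely many $n\ge0$. Hence
$$\limsup_k\sum_nm_k(n)\,\|z_n-H_q(x_n)F_q(y_n)\|\le9\cdot2^{-q}.$$
The map $(H_q\circ p)F_q$ is continuous, so $(y_n,H_q(x_n)F_q(y_n))$ is generic for the measure on its graph. Also $(H_q\circ p)F_q\to(H\circ p)F$ in $L^1(\kappa)$. Testing against Lipschitz functions and letting $q\to\infty$, we see that $(y_n,z_n)$ is generic for the measure on the graph of $(H\circ p)F$. Since $x_n=p(y_n)$ and $p$ is continuous, the proof is complete.
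\end{proof}

\section{Skew products on tori}\label{s4}

We now prove Theorems \ref{A} and \ref{B}. Fix an irrational $\alpha$.

\subsection{Shadowing in circle towers}
A t.d.s.\ $(W,R)$ is a \emph{circle tower of height $d$} if it has factors
$$W=W_d\to W_{d-1}\to\cdots\to W_0=\{\mathrm{pt}\}$$
such that each $W_j$ with $j\ge1$ carries a free continuous action of $\T$ which commutes with $R$ and has orbit space $W_{j-1}$. No transitivity is required.

\begin{prop}\label{shadow}
Let $(W,R)$ be a circle tower of height $d$. Let $(w_n)_{n\ge0}$ be a sequence in $W$ with $m_k\{n:w_{n+1}\ne Rw_n\}\to0$. Then there are a subsequence $\m'$ of $\m$, a minimal skew product $T$ over $\alpha$ on $\T^{d+1}$ and a point $x_0$ such that
$$\inf_{g\in C(\T^{d+1})}\|f(w_n)-g(T^nx_0)\|_{\m'}=0\qquad\text{for every }f\in C(W).$$
\end{prop}

\begin{proof}
Let $Y=W^\Z\times\T$, and let $S$ be the product of the shift and the rotation by $\alpha$. Extend $(w_n)$ to negative $n$ in any way and put $y_0=((w_n),0)$. Choose $\m'$ so that $y_0$ is generic for some measure $\kappa$. By hypothesis, $\omega(1)=R\omega(0)$ for $\kappa$-a.e.\ $(\omega,t)$. Let $q_j(\omega,t)$ be the image of $\omega(0)$ in $W_j$. Then $q_j\circ S=R\circ q_j$ almost everywhere.

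We show by induction on $j$ that there is a model $(\T^{j+1},T,x_0,p)$ in which $T$ is a skew product over $\alpha$ and $q_j$ is $\A_p$-measurable. For $j=0$ take the rotation, with $x_0=0$ and $p(\omega,t)=t$.

Suppose that the claim holds for some $j<d$. Choose a Borel section $s:W_j\to W_{j+1}$. Define $F:Y\to U(1)$ and $\sigma:W_j\to U(1)$ by
$$q_{j+1}(y)=F(y)\cdot s(q_j(y)),\qquad R\,s(w)=\sigma(w)\cdot s(Rw).$$
Then $F\circ S=(\sigma\circ q_j)F$ almost everywhere, so $F$ is a generalized eigenfunction over $\A_p$. Theorem \ref{step} with $r=1$ gives a model on $\T^{j+2}$, which is again a skew product over $\alpha$. Its factor contains $q_j$ and $F$, and hence $q_{j+1}$.

For $j=d$ we obtain $f\circ q_d=g_0\circ p$ for some $g_0\in L^2(\nu)$. By the definition of a model,
$$\|f(w_n)-g(T^nx_0)\|_{\m'}=\|g_0-g\|_{L^2(\nu)}$$
for every continuous $g$. Continuous functions are dense in $L^2(\nu)$, and the proposition follows.
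\end{proof}

\subsection{Short intervals}
In this subsection $\E^*$ denotes either $\E$ or $\E^{\log}$, and orthogonality is taken in the corresponding sense.

\begin{prop}\label{short}
Let $u$ be a bounded sequence which is orthogonal to every minimal skew product over $\alpha$ on $\T^{d+1}$. Let $(W,R)$ be a circle tower of height $d$, let $f\in C(W)$, and put
$$\Theta_H(n)=\max_{w\in W}\ \re\ \E_{h\le H}\,u(n+h)f(R^hw).$$
Then $\limsup_{H\to\infty}\limsup_{N\to\infty}\E^*_{n\le N}\Theta_H(n)\le0$.
\end{prop}

\begin{proof}
We may assume that $|u|\le1$ and $|f|\le1$. Suppose that the conclusion fails. Then there are $c>0$ and $H_k\to\infty$ with $\limsup_N\E^*_{n\le N}\Theta_{H_k}(n)>c$ for every $k$. Put $N_0=0$. Choose $N_k$ increasing so fast that the measures $m_k$ which define $\E^*_{n\le N_k}$ satisfy
$$m_k(\Theta_{H_k})>c,\qquad H_kv_k\to0,\qquad m_k([0,N_{k-1}+H_k])\to0 .$$
There is a residue class $Q_k$ modulo $H_k$ with
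\begin{equation}\label{e7}
H_k\sum_{n\in Q_k}m_k(n)\Theta_{H_k}(n)>c .
\end{equation}

Call $n\in Q_k$ \emph{admissible} if $N_{k-1}\le n\le N_k-H_k$. For such $n$, choose a point $w$ attaining the maximum in $\Theta_{H_k}(n)$, and set $w_{n+h}=R^hw$ for $1\le h\le H_k$. These intervals are disjoint, also for different $k$. Define $w_n$ arbitrarily at the remaining times.

The intervals $(n,n+H_k]$ with $n\in Q_k$ not admissible lie in
$$Z_k=(-\infty,N_{k-1}+H_k]\cup(N_k-H_k,\infty).$$
Since $\max_nm_k(n)\le v_k$, we have $m_k(Z_k)\to0$. Moreover,
$$\sum_{n\in Q_k}\sum_{h=1}^{H_k}|m_k(n+h)-m_k(n)|\le H_kv_k\to0 .$$
Together with \eqref{e7}, these two facts give
$$\liminf_k\ \re\sum_nm_k(n)u(n)f(w_n)\ge c .$$
The set $\{n\ge0:w_{n+1}\ne Rw_n\}$ is contained in $Q_k\cup Z_k$, and $m_k(Q_k)\le1/H_k+v_k\to0$. So Proposition \ref{shadow} applies. It gives $\m'$, $T$, $x_0$ and a continuous $g$ with $\|f(w_n)-g(T^nx_0)\|_{\m'}<c/2$. Along $\m'$ the averages of $u(n)g(T^nx_0)$ then have real part at least $c/2$ in the limit. This contradicts the hypothesis on $u$.
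\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $W=\T^{s+1}$ and
$$R(t_0,\dots,t_s)=(t_0,\,t_1+t_0,\,\dots,\,t_s+t_{s-1}),\qquad f(t_0,\dots,t_s)=e(t_s).$$
This is a circle tower of height $s+1$, and $f(R^ht)=e\big(\sum_{j=0}^s\binom hjt_{s-j}\big)$. As $t$ varies, we obtain every sequence $e(P(h))$ with $\deg P\le s$. The constant term of $P$ is free, so $\Theta_H(n)$ is the supremum appearing in the theorem. Now apply Proposition \ref{short}.
\end{proof}

\subsection{Nilsequences}
The parameter $g$ in \eqref{nil} ranges over a non-compact group. The standard remedy is to pass to the group of polynomial sequences; see \cite[Chapter 14]{HK}. For the facts used about lattices and rational structures, see \cite[Chapter 5]{CG}.

\begin{lem}\label{hp}
For every nilmanifold $G/\Gamma$ there are a circle tower $(W,R)$ and a continuous map $\iota:W\to G/\Gamma$ with the following property. Every sequence $(g^hy)_{h\in\Z}$, with $g\in G$ and $y\in G/\Gamma$, equals $(\iota(R^hw))_{h\in\Z}$ for some $w\in W$.
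\end{lem}

\begin{proof}
Let $\mathfrak g=\mathfrak g_0=\mathfrak g_1\supset\mathfrak g_2\supset\cdots\supset\mathfrak g_{s+1}=0$ be the lower central series of the Lie algebra of $G$. Its terms are rational for the structure defined by $\Gamma$. The maps
$$h\mapsto\sum_{i=0}^s\binom hi\xi_i\qquad(\xi_i\in\mathfrak g_i)$$
form a rational nilpotent Lie algebra $\mathfrak p$ under the pointwise bracket. Pointwise exponentiation gives a connected, simply connected nilpotent group $P$ of sequences in $G$.

Let $P_\Gamma\subset P$ consist of the sequences with values in $\Gamma$. The set $\log\Gamma$ lies between two rational lattices of $\mathfrak g$. So $\log P_\Gamma$ lies between two rational lattices of $\mathfrak p$, and $P_\Gamma$ is discrete and cocompact. The shift $h\mapsto h+1$ is an automorphism of $P$ which preserves $P_\Gamma$ and is unipotent on $\mathfrak p$. Let $R$ be the induced map on $W=P/P_\Gamma$, and let $\iota$ be evaluation at $h=0$. For $g,g'\in G$, the sequence $h\mapsto g^hg'$ is a product of two elements of $P$. This gives the stated property.

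Finally, a nilmanifold with a unipotent automorphism is a circle tower. Indeed, the centre of its Lie algebra is rational and invariant, so it contains a rational line which is fixed pointwise. The corresponding one-parameter subgroup defines a free circle action commuting with the automorphism. The quotient is a nilmanifold of smaller dimension with a unipotent automorphism, and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
(1) $\Leftrightarrow$ (2) is part of Theorem \ref{tao}.

(2) $\Rightarrow$ (3) holds because distal systems have zero entropy.

(3) $\Rightarrow$ (4) holds because skew products are distal.

(4) $\Rightarrow$ (1). Let $G/\Gamma$ and $F$ be as in Theorem \ref{tao}, and take $(W,R)$ and $\iota$ from Lemma \ref{hp}. Then $(W\times\T,R\times\mathrm{id})$ is also a circle tower. Apply Proposition \ref{short} to it, with $u=\lio$, logarithmic averages and $f(w,t)=e(t)F(\iota(w))$. Because $t$ is free,
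$$\Theta_H(n)\ge\sup_{g\in G,\ y\in G/\Gamma}\big|\E_{h\le H}\,\lio(n+h)F(g^hy)\big| .$$
So \eqref{nil} holds, and Theorem \ref{tao} gives (1).

For the last assertion, let $T$ be a minimal skew product on a torus. The torus is connected, so each $T^{q^2}$ with $q\ge1$ is again a minimal skew product. Since $\lio(n)=\sum_{q^2\mid n}\mob(n/q^2)$, we have
$$\E_{n\le N}\,\lio(n)f(T^nx)=\sum_{q\ge1}\frac1N\sum_{j\le N/q^2}\mob(j)f(T^{q^2j}x).$$
The $q$-th term is bounded by $\|f\|_\infty/q^2$, and it tends to $0$ by hypothesis. Thus $\lio$ is orthogonal to $T$. By partial summation it is also logarithmically orthogonal to $T$, and (4) follows.
\end{proof}

\section{Distal sequences and the distal factor}\label{s5}

We apply Theorem \ref{step} transfinitely to obtain Theorem \ref{D}, and then deduce Theorem \ref{C}.

\begin{proof}[Proof of Theorem \ref{D}]
The Koopman operator on $L^2(\mu)$ has countably many eigenvalues. So all but countably many $\alpha$ are irrational and such that no $e(j\alpha)$ with $j\ne0$ is an eigenvalue. Fix such an $\alpha$.

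Let $\rho$ be a limit point of the averages of $(S^n\omega_0,n\alpha)$ along $\m$. It is a joining of $\mu$ and Lebesgue measure. For $j\ne0$, the function $g=E_\rho(e(jt)|\Omega)$ satisfies $g\circ S=e(j\alpha)g$, and so it vanishes. Hence $\rho=\mu\times\mathrm{Leb}$. Thus $y_0=(\omega_0,0)$ is generic for $\kappa=\mu\times\mathrm{Leb}$ on $Y=\Omega\times\T$.

We define models $(X_\beta,T_\beta,x_\beta,p_\beta)$ for countable ordinals $\beta$, with factors $\A_\beta\subset\D(Y)$. Begin with the rotation by $\alpha$ and $p_0(\omega,t)=t$. If $\A_\beta$ is saturated, stop. Otherwise some generalized eigenfunction $F$ over $\A_\beta$ is not $\A_\beta$-measurable. It is $\D(Y)$-measurable, because $\D(Y)$ is saturated. Theorem \ref{step} gives the next model, with $\A_\beta\subsetneq\A_{\beta+1}\subset\D(Y)$.

At a countable limit ordinal take the inverse limit, together with the points and the maps $p_\beta$. It is metrizable, minimal and distal. It is a model, since genericity can be tested on continuous functions that come from earlier stages.

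The spaces $L^2(\A_\beta)$ increase strictly inside the separable space $L^2(\kappa)$. So the process stops at a countable ordinal. The final factor is saturated and contained in $\D(Y)$, and therefore equals $\D(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Put $U_D=E(U|\D(\Omega))$. Let $a(n)=f(T^nx)$ be a distal sequence. Let $\rho$ be any limit point of the averages of $(S^nu,T^nx)$ along $\m$. By Lemma \ref{char}, $U-U_D$ is orthogonal to $f$ in $L^2(\rho)$. It is also orthogonal to $U_D$. Hence
$$\|u-a\|_\m\ge\|U-f\|_{L^2(\rho)}\ge\|U-U_D\|_{L^2(\mu)} .$$
If $U_D=0$, then $\int U\bar f\,d\rho=0$ for every such $\rho$, and so $m_k(u\bar a)\to0$.

For the opposite direction, take $(X,T,x_0,p)$ from Theorem \ref{D} with $\omega_0=u$. The sets $A\subset\Omega$ with $A\times\T\in\D(\Omega\times\T)$ form a saturated factor of $\Omega$, and this factor contains $\D(\Omega)$. So there are $f_j\in C(X)$ with $f_j\circ p\to U_D$ in $L^2(\mu\times\mathrm{Leb})$. Put $a_j(n)=f_j(T^nx_0)$. By Theorem \ref{D}(2),
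$$\|u-a_j\|_\m=\|U-f_j\circ p\|_2\longrightarrow\|U-U_D\|_2,\qquad
\lim_km_k(u\bar a_j)\longrightarrow\|U_D\|_2^2$$
as $j\to\infty$. The first limit proves the formula. The second shows that $U_D=0$ if $u$ is orthogonal to all distal sequences. Finally, $U$ generates the $\sigma$-algebra of $\Omega$ under $S$. So $U=U_D$ exactly when the system is distal.
\end{proof}

Every subsequence of the averages has a further subsequence along which $u$ is generic. This gives the following.

\begin{cor}
A bounded sequence is orthogonal to all minimal distal systems if and only if $E(U|\D(\Omega))=0$ in each of its Furstenberg systems along ordinary averages. The same holds for logarithmic averages.
\end{cor}

Points of a distal system are $\F_{ip}^*$-recurrent \cite{F81}. So Theorem \ref{C} also has a combinatorial consequence.

\begin{cor}
Let $A\subset\Z_+$, and suppose that $1_A$ has a distal Furstenberg system along $\m$. For every $\ep>0$ there are a minimal distal system $(X,T)$, a point $x$ and an open set $O$ such that $B=\{n\ge0:T^nx\in O\}$ satisfies $\limsup_km_k(A\triangle B)<\ep$. Moreover, $B-b$ meets every IP-set for each $b\in B$.
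\end{cor}

\begin{proof}
Choose a distal sequence $f(T^nx)$ within $\sqrt\ep/2$ of $1_A$ in the seminorm $\|\cdot\|_\m$, and take $O=\{\re f>1/2\}$. Then $1_{A\triangle B}(n)\le4|1_A(n)-f(T^nx)|^2$. For $b\in B$, the set $B-b$ contains the return times of $T^bx$ to its neighbourhood $O$.
\end{proof}

We end with an example showing that Theorem \ref{C} is false for $\infty$-step nilsystems.

\begin{exmp}\label{ex}
The sequence $u(n)=e(\sqrt n)$ is a limit in mean of distal sequences, but it is orthogonal to every minimal $\infty$-step nilsystem.
\end{exmp}

\begin{proof}
The sequence $u$ is equidistributed on the circle, and $u(n+1)-u(n)\to0$. So its Furstenberg system along ordinary averages is the identity map on the circle. This system is distal, and Theorem \ref{C} gives the first assertion.

A minimal $\infty$-step nilsystem is an inverse limit of minimal nilsystems \cite{5p}, and so it has a unique invariant measure $\nu$. Hence $\E_{h\le H}f(T^{n+h}x)\to\int f\,d\nu$ uniformly in $n$. Since $u$ varies slowly and has mean zero, $\E_{n\le N}u(n)f(T^nx)\to0$.
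\end{proof}

\end{document}
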